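\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}
\numberwithin{proposition}{section}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\sym}{\operatorname{sym}}

\title[Signs of quantum fluctuations]{Signs of quantum fluctuations on the modular surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\phi_j$ run over the Hecke--Maass cusp forms on the modular surface, and let $\psi$ be a sufficiently smooth real cuspidal function. The matrix elements $\int \psi\phi_j^2$ tend to zero, and their variance is known. A conjecture from quantum chaos predicts that their fluctuations are Gaussian.

We assume the Generalized Riemann Hypothesis. Unless the matrix elements all vanish, we prove that a positive proportion of them are positive and a positive proportion are negative. The proportion is bounded below by an absolute constant. We also prove that no rescaling gives them a limiting distribution other than the point mass at zero. In particular the Gaussian prediction fails at every scale.
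\end{abstract}

\maketitle

\section{Introduction}

Let $X=\operatorname{SL}_2(\mathbb Z)\backslash\mathbb H$, with area element $dA=y^{-2}\,dx\,dy$. Let $\{\phi_j\}$ be an orthonormal basis of real valued Hecke--Maass cusp forms on $X$, with Laplace eigenvalues $\frac14+t_j^2$ and Hecke eigenvalues $\lambda_j(m)$. The diagonal matrix elements of a bounded function $\psi$ on $X$, which we call an observable, are
\[
\mu_j(\psi)=\int_X \psi\,\phi_j^2\,dA .
\]
If $\psi$ is continuous with mean zero then $\mu_j(\psi)\to0$, by the quantum unique ergodicity theorem of Lindenstrauss \cite{Lin} and Soundararajan \cite{SoundQUE}. This article concerns the way in which these numbers fluctuate about their limit.

For chaotic systems, Feingold--Peres \cite{FP} and Eckhardt et al.\ \cite{EFK} predicted that the fluctuations are Gaussian, with a variance determined by the classical flow. The analogous statement for Wigner matrices is a theorem \cite{BL,CES}, while for the quantum cat map Kurlberg--Rudnick \cite{KR} conjectured a different law. On the modular surface the variance was computed by Luo--Sarnak \cite{LS} for holomorphic forms, and by Zhao \cite{Zhao} and Sarnak--Zhao \cite{SZ} for Maass forms. Their results show that $\mu_j(\psi)$ has size $t_j^{-1/2}$ in mean square. They leave open the distribution of the matrix elements, and even whether each sign occurs a positive proportion of the time. The fourth moment of $t_j^{1/2}\mu_j(\psi)$ is expected to be unbounded, so a direct comparison of moments should not settle these questions.

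We address both under the Generalized Riemann Hypothesis (GRH). Let $g$ also run over the basis $\{\phi_j\}$, with spectral parameter $t_g$ and Hecke eigenvalues $\lambda_g(m)$. We consider real cuspidal observables
\begin{equation}\label{eq:class}
\psi=\sum_g a_g\,g,\qquad a_g\ll \exp\big(-(\log t_g)^4\big).
\end{equation}
We call $\psi$ \emph{non-degenerate} if $a_gL(\frac12,g)\neq0$ for some $g$. If $\psi$ is degenerate then $\mu_j(\psi)=0$ for every $j$, as we recall below. By Weyl's law there are $(\frac14+o(1))T^2$ forms with $T\le t_j\le 2T$.

\begin{theorem}\label{thm:sign}
Assume GRH. There is an absolute constant $c>0$ with the following property. Let $\psi$ be as in \eqref{eq:class} and non-degenerate, and let $\varepsilon>0$. Then for all sufficiently large $T$, and for each choice of sign,
\[
\#\Big\{T\le t_j\le 2T:\ \pm\,t_j^{1/2}\mu_j(\psi)\ge (\log T)^{-1/4-\varepsilon}\Big\}\ge c\,T^2 .
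\]
The exponent $\frac14$ is sharp: all but $o(T^2)$ of the forms with $T\le t_j\le 2T$ satisfy $t_j^{1/2}|\mu_j(\psi)|\le(\log T)^{-1/4+\varepsilon}$.
\end{theorem}

The link with $L$-functions is Watson's formula \cite{Wat}. If $g$ is odd then $\mu_j(g)$ and $L(\frac12,g)$ both vanish. If $g$ is even then $\mu_j(g)^2$ is an absolute positive constant times
\[
\frac{\Lambda(\frac12,g)\,\Lambda(\frac12,\sym^2\phi_j\times g)}{\Lambda(1,\sym^2\phi_j)^2\,\Lambda(1,\sym^2 g)},
\]
where $\Lambda$ denotes the completed $L$-function. The formula says nothing about the sign of $\mu_j(g)$, and for a general $\psi$ it does not determine the size of $\mu_j(\psi)$ either. By GRH we mean the Riemann Hypothesis for the functions $L(s,\sym^2 g)$, $L(s,g\times g')$ and $L(s,\sym^2\phi_j\times g)$.

\subsection{The limiting distribution}

The conjectures of Keating and Snaith \cite{KS} suggest that the central values in Watson's formula are log-normal. This is not compatible with a Gaussian law for $\mu_j(g)$. Our second theorem excludes every limit law other than the trivial one, for all observables in our class.

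\begin{theorem}\label{thm:law}
Assume GRH, and let $\psi$ be as in \eqref{eq:class}. Let $\sigma(T)>0$ be arbitrary. Suppose that along a sequence $T\to\infty$ the distribution of the numbers
\[
t_j^{1/2}\mu_j(\psi)/\sigma(T),\qquad T\le t_j\le 2T,
\]
converges weakly to a probability measure on $\mathbb R$. Then this measure is the point mass at $0$.
\end{theorem}

\subsection{The class of observables}

Condition \eqref{eq:class} holds for finite combinations of cusp forms. It also holds for every cuspidal $\psi$ of Gevrey class, meaning that $\|\Delta^m\psi\|_2\le (Cm)^{Cm}$ for some $C$ and all $m\ge1$. One obtains compactly supported examples by applying the operator of Lindenstrauss--Venkatesh \cite{LV}, which has cuspidal image, to a Gevrey bump function.

The condition is somewhat stronger than smoothness, and we do not treat all smooth cuspidal functions. Nor do we treat observables with a component in the continuous spectrum. The method does not show that the two signs are equally frequent.

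\subsection{Main Estimates}

Fix a smooth function $h$ which is positive on $(1,2)$ and zero elsewhere, with $\int uh(u)\,du=\pi^2/2$. Put $\omega_j=2/L(1,\sym^2\phi_j)$ and
\[
\A(F)=\frac1{T^2}\sum_j \omega_j\,h\Big(\frac{t_j}{T}\Big)F(\phi_j).
\]
By the \emph{measure} of a set of forms we mean the value of $\A$ on its indicator function. Let
\[
Y_j(\psi)=t_j^{1/2}\mu_j(\psi)/\omega_j .
\]
We usually drop the index $j$. Throughout, $\delta>0$ is a sufficiently small absolute constant, and $C$ denotes an absolute constant that may change from line to line. For even $g$ with $t_g\le T^\delta$, and $T\le t_j\le2T$, Watson's formula and Stirling's formula \eqref{eq:stirling} give
\begin{equation}\label{eq:watson}
Y_j(g)^2=c_g\,L(\tfrac12,\sym^2\phi_j\times g)\big(1+O(T^{-1})\big),\qquad
c_g\asymp\frac{L(\frac12,g)}{t_g\,L(1,\sym^2g)} .
\end{equation}
Here $c_g\ge0$ by Katok--Sarnak \cite{KaS}. The convexity bound and the bound $L(1,\sym^2g)\gg t_g^{-\varepsilon}$ of Hoffstein--Lockhart \cite{HL} show that $c_g\ll1$.

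We compare the family with the Sato--Tate model. Let the angles $\vartheta_p\in[0,\pi]$ be independent with density $\frac2\pi\sin^2\vartheta$, and put $u_p=1+2\cos2\vartheta_p$. Thus $|u_p|\le3$, $\E u_p=0$ and $\E u_p^2=1$. The symbols $\E$ and $\|\cdot\|_q$ refer to this model from now on. The functions
\[
U(r)=\prod_{p^a\|r}\frac{\sin (2a+1)\vartheta_p}{\sin\vartheta_p}
\]
are orthonormal polynomials in the variables $u_p$. We evaluate a function of these variables at $\phi_j$ by setting $u_p=\lambda_j(p^2)$, and then $U(r)$ becomes $\lambda_j(r^2)$. A polynomial has \emph{length} at most $R$ if it is a linear combination of the $U(r)$ with $r\le R$. The length of a product is at most the product of the lengths. We show in Section \ref{sec:second} that every polynomial $Q$ of length at most $T^\delta$ satisfies
\begin{equation}\label{eq:orth}
\A(Q)=\E\,Q+O\big(T^{-1/4}\|Q\|_2\big).
\end{equation}

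Let $\theta>0$ be a constant which is small in terms of $\delta$, and set
\[
\tau=\log\log T,\qquad D=\exp(5\tau^{1/4}),\qquad K=\tau^{1/3},
\]
\[
J=\lceil 20\log D\rceil,\qquad x_*=T^{\theta e^{-2J}} .
\]
Note that $J=o(K)$. We call $g$ \emph{admissible} if it is even, $\log t_g\le2\tau^{1/4}$ and $c_g\ge(\log T)^{-10}$. There are fewer than $D-1$ admissible forms. A \emph{weight} is a polynomial $W$ in the $u_p$ with $p\le x_*$ which has length at most $T^{\delta/2}$, is non-negative for all real values of the variables, and satisfies $\|W\|_4\le2$.

For each admissible $g$ we define a positive polynomial $M_g$ in \eqref{eq:mollifier}, and we put
\[
Z_g=Y(g)\,M_g .
\]
The next three propositions control the moments of $Z_g$, even after conditioning on the primes up to $x_*$. In each of them we assume GRH, $g$ is admissible, $W$ is a weight, and all constants are absolute.

\begin{proposition}\label{prop:fourth}
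We have $\A(WZ_g^4)\ll \E W+D^{-10}$.
\end{proposition}

\begin{proposition}\label{prop:second}
There is $c_1>0$ such that $\A(WZ_g^2)\ge c_1\,\E W-O(D^{-10})$.
\end{proposition}

\begin{proposition}\label{prop:first}
We have $\A(WZ_g)\ll T^{-1/5}$.
\end{proposition}

With $W=1$ these estimates show that $\mu_j(g)$ takes each sign a positive proportion of the time. To pass to $\psi$, we show that the primes up to $x_*$ almost always single out one term of $\sum_g a_gY(g)$ whose predicted size dominates all the others. We then apply the propositions to each $g$ on the set where it is singled out.

Positive mollifiers made of truncated exponentials come from the work of Radziwi\l\l--Soundararajan \cite{RS}. Lester--Radziwi\l\l\ \cite{LR} used them to detect the signs of half-integral weight Fourier coefficients, together with a mollified form of the moment bounds of Soundararajan \cite{SoundMom} and Harper \cite{Har1}. Section \ref{sec:fourth} follows that method. Conditioning on small primes through polynomial approximation appears in Harper \cite{Har2}. The domination of a linear combination of $L$-functions by one of its terms was exploited by Bombieri--Hejhal \cite{BH}. Here the number of terms grows with $T$, and we obtain domination from an integration by parts familiar in the theory of spin glasses \cite{CH}.

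\section{The Proof of Theorem \ref{thm:sign}}

\subsection{Preliminary results}

For an even integer $\ell\ge2$ let $E_\ell(x)=\sum_{s\le\ell}x^s/s!$. For all real $x$,
\begin{equation}\label{eq:trunc}
0<E_\ell(x)\le e^{|x|},\qquad E_\ell(x)E_\ell(-x)\ge1,\qquad |e^{-x}E_\ell(x)-1|\le2^{-\ell}e^{3|x|}.
\end{equation}
Indeed, the even function $E_\ell(x)E_\ell(-x)$ has derivative $\frac{x^\ell}{\ell!}(E_\ell(x)-E_\ell(-x))$, which is non-negative for $x\ge0$. This gives the second inequality and the positivity. The third holds because the tail of the exponential series is at most $2^{-\ell}e^{2|x|}$. When $|x|\le\ell/10$ the last bound in \eqref{eq:trunc} is at most $e^{-\ell/3}$.

We will often use Hoeffding's inequality. If $F$ is a sum of independent centered variables $F_p$ with $\sum_p\sup|F_p|^2\le v$, then
\begin{equation}\label{eq:hoeff}
\E e^{sF}\le e^{s^2v/2}\quad(s\in\mathbb R),\qquad \|F\|_q\ll\sqrt{qv}\quad(q\ge1).
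\end{equation}
We also use the bound $p^{7/64}$ of Kim--Sarnak \cite{Kim} for the Satake parameters of a Hecke--Maass form at $p$.

\begin{lemma}\label{lem:primes}
Assume GRH. Let $L(s)=\sum a(m)m^{-s}$ be either $L(s,\sym^2g)$, or $L(s,g\times g')$ with $g\ne g'$. Let $\mathfrak c$ be its analytic conductor. If $x\ge y\gg(\log\mathfrak c)^4$ then
\[
\sum_{y<p\le x}\frac{a(p)}p\ll1,\qquad L(1)\asymp\prod_{p\le y}L_p(1)\asymp\exp\Big(\sum_{p\le y}\frac{a(p)}p\Big).
\]
In particular, for admissible $g,g'$ and $x\ge3$,
\begin{equation}\label{eq:cov}
\sum_{p\le x}\frac{\lambda_g(p)\lambda_{g'}(p)}p=1_{g=g'}\log\log x+O(\tau^{1/4}).
\end{equation}
\end{lemma}

\begin{proof}
The function $L(s)$ is entire and its local parameters are at most $p^{7/32}$. The explicit formula \cite[Chapter 5]{IK} gives $\sum_{p\le x}a(p)\log p\ll x^{3/4}\log\mathfrak c$, since the higher prime powers contribute $O(x^{23/32})$. Also $\log L_p(1)=a(p)/p+O(p^{-25/16})$. The first assertions follow by partial summation. For \eqref{eq:cov}, take $y=\tau$, use $\lambda_g(p)^2=1+\lambda_g(p^2)$, and bound the contribution of the primes up to $\tau$ by $O(\tau^{7/32})$.
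\end{proof}

The next lemma lets us remove the weights $\omega_j$.

\begin{lemma}\label{lem:weights}
Assume GRH. Then $\A(\omega^2)+\A(\omega^{-2})\ll1$. Consequently a set $\mathcal S$ of forms with $T\le t_j\le2T$ has measure $\ll(|\mathcal S|/T^2)^{1/2}$, and it has measure $o(1)$ if and only if $|\mathcal S|=o(T^2)$.
\end{lemma}

\begin{proof}
Let $R=\sum_{p\le(\log T)^4}u_p/p$. At $\phi_j$ we have $\omega_j\asymp e^{-R}$ by Lemma \ref{lem:primes}, and $R\ll(\log T)^{7/8}$. So \eqref{eq:trunc} gives $e^{\pm2R}\ll E_\ell(\pm2R)$ with $\ell=2\lceil(\log T)^{9/10}\rceil$. These polynomials have length $T^{o(1)}$, and their $L^2$ norms are $O(1)$ by \eqref{eq:hoeff}. The first claim now follows from \eqref{eq:orth}.

The bound for the measure of $\mathcal S$ follows by Cauchy--Schwarz. In the same way $T^{-2}\sum_{\mathcal S}h(t_j/T)=\A(1_{\mathcal S}/\omega)\ll\A(1_{\mathcal S})^{1/2}$. This gives the last claim, by Weyl's law and the positivity of $h$ on $(1,2)$.
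\end{proof}

\subsection{Conditioning on the small primes}

Let $\G$ be the set of admissible $g$ with $a_g\ne0$. Since $\psi$ is non-degenerate, $\G$ contains a fixed form $g_1$ for all large $T$. For admissible $g$ put
\[
S_g=\sum_{p\le x_*}s_{g,p}\,u_p,\qquad s_{g,p}=\frac{\lambda_g(p)}{2\sqrt p}.
\]
By \eqref{eq:cov}, the bounds \eqref{eq:hoeff} hold for $S_g$ with $v\ll\tau$. Hence
\begin{equation}\label{eq:max}
\E\max_{g\in\G}|S_g|\ll\sqrt{\tau\log D}\ll\tau^{5/8}.
\end{equation}

\begin{lemma}\label{lem:condition}
Assume GRH. There is an absolute constant $c_0>0$ such that the following holds. Let $F:\mathbb R^{\G}\to[0,1]$ be $1$-Lipschitz for the supremum norm, and evaluate it at the vector $(S_g)_{g\in\G}$. Then $\A(F)=\E F+O(D^{-5})$, and for each $g\in\G$ and each sign,
\[
\A\big(F\,1_{\pm Z_g\ge c_0}\big)\ge c_0\,\E F-O(D^{-5}).
\]
\end{lemma}

\begin{proof}
Apply Jackson's operator of degree $k=\lceil D^{16}\rceil$ in each variable on the cube $[-D^{10},D^{10}]^{\G}$. This operator is positive and preserves constants. We obtain a polynomial $Q$ with $0\le Q\le1$ and $|F-Q|\ll D\cdot D^{10}/k\le D^{-5}$ on the cube. Its total degree is at most $m=2k\lceil D\rceil\ll D^{17}$. Outside the cube, Chebyshev's bound for the growth of a polynomial, applied on lines through the origin, gives $|Q(x)|\le(2\|x\|_\infty/D^{10})^m$. Therefore
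\[
|F-Q|\le W':=CD^{-5}+2\sum_{g\in\G}\big(2S_g/D^{10}\big)^m
\]
for all real values of the $u_p$. By \eqref{eq:hoeff} each term of the sum has $L^4$ norm at most $(Cm\tau/D^{20})^{m/2}\le D^{-m}$. So $\|W'\|_4\ll D^{-5}$.

Put $W=Q+W'$, so that $F\le W\le F+2W'$. Since $x_*^m\le T^{\delta/2}$, both $W$ and $W'$ are weights. Proposition \ref{prop:fourth} and \eqref{eq:orth} give $\A(W'(1+Z_g^4))\ll D^{-5}$. We may therefore replace $W$ by $F$ in \eqref{eq:orth} and in the three propositions, at the cost of $O(D^{-5})$. This proves the first claim, and it gives
\[
\A(FZ_g)\ll D^{-5},\quad \A(FZ_g^2)\ge c_1\E F-O(D^{-5}),\quad \A(FZ_g^4)\ll\E F+D^{-5}.
\]

For any $N>0$ we have $Z^2\le N|Z|+Z^4/N^2$. Taking $N$ to be a large constant gives $\A(F|Z_g|)\ge c_2\E F-O(D^{-5})$ with an absolute $c_2>0$. Next,
\[
\tfrac12(|Z|\pm Z)\le c_0+N\,1_{\pm Z\ge c_0}+Z^4/N^3 .
\]
Multiply by $F$ and average. The second claim follows on taking $N$ large and then $c_0$ small.
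\end{proof}

\subsection{The dominant term}

Let $B\ge1/\log T$. We compare the terms $a_gY(g)$ with each other and with the level $B$. Adjoin an index $0$ to $\G$ to form $\G_0$, and put $s_{0,p}=0$ and $S_0=0$. Define
\[
l_0=\log B,\qquad l_g=\log|a_g|+\tfrac12\log c_g-\tfrac14\tau\quad(g\in\G).
\]
We will see that $e^{l_g+S_g}$ is the predicted size of $a_gY(g)$. For $g\in\G_0$ let
\[
q_g=\frac{\exp((l_g+S_g)/K)}{\sum_{g'\in\G_0}\exp((l_{g'}+S_{g'})/K)},\qquad\text{and put}\qquad \rho(B)=1-\E q_0 .
\]
The functions $q_g$ and $1-\sum_gq_g^2$ take values in $[0,1]$ and are $(4/K)$-Lipschitz in $(S_g)_{g\in\G}$. So Lemma \ref{lem:condition} applies to them.

\begin{lemma}\label{lem:freeze}
Assume GRH. Uniformly in $B$,
\[
\A\Big(\sum_{g\in\G_0}q_g\,1_{q_g<3/4}\Big)\ll\tau^{-1/24}.
\]
\end{lemma}

\begin{proof}
Consider $f_p=\sum_gq_gs_{g,p}$ as a function of $u_p$, with the other variables fixed. Its first derivative is $1/K$ times the variance of $s_{g,p}$ under the probability vector $(q_g)$. Its second derivative is $1/K^2$ times the third central moment. As $|s_{g,p}|\le p^{-25/64}$, this gives
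\[
f_p'=\frac1{2K}\sum_{g,g'}q_gq_{g'}(s_{g,p}-s_{g',p})^2,\qquad f_p''\ll p^{-75/64}.
\]
Since $u_p$ is bounded, with mean $0$ and variance $1$, Taylor's theorem shows that $\E(u_pf_p)=\E f_p'+O(p^{-75/64})$. Summing over $p\le x_*$, we get
\[
\E\sum_gq_gS_g=\frac1{2K}\,\E\sum_{g,g'}q_gq_{g'}\sum_{p\le x_*}(s_{g,p}-s_{g',p})^2+O(1).
\]
The left side is $O(\tau^{5/8})$ by \eqref{eq:max}. For distinct $g,g'\in\G_0$ the sum over $p$ is $\gg\tau$, by \eqref{eq:cov}. Hence $\E(1-\sum_gq_g^2)\ll K\tau^{-3/8}=\tau^{-1/24}$. Lemma \ref{lem:condition} gives the same bound for $\A(1-\sum_gq_g^2)$. Finally, $\sum_gq_g1_{q_g<3/4}\le4\sum_gq_g(1-q_g)$.
\end{proof}

\begin{lemma}\label{lem:dichotomy}
Assume GRH. Uniformly for $B\ge1/\log T$, and for each sign,
\begin{align}
\A\big(1_{\pm Y(\psi)\ge Be^{K/2}}\big)&\ge c_0\,\rho(B)-o(1),\label{eq:large}\\
\A\big(1_{|Y(\psi)|>Be^{-K/2}}\big)&\le\rho(B)+o(1).\label{eq:small}
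\end{align}
For fixed $\varepsilon>0$, we have $\rho(B)\to1$ if $B\le(\log T)^{-1/4-\varepsilon}$, and $\rho(B)\to0$ if $B\ge(\log T)^{-1/4+\varepsilon}$.
\end{lemma}

\begin{proof}
We first discard the even forms outside $\G$. If $t_g\le T^\delta$, then \eqref{eq:watson} and Proposition \ref{prop:twisted} below with $r=1$ give $\A(Y(g)^2)\ll c_gt_g$. If $t_g>T^\delta$, then trivially $\A(|Y(g)|)\ll T^{1/2}\sup|g|\ll t_g^C$. So \eqref{eq:class} and the definition of admissibility give
\[
\sum_{g\notin\G}|a_g|\,\A(|Y(g)|)\ll(\log T)^{-5}.
\]
We combine this with Proposition \ref{prop:fourth} for $W=1$, and with Lemma \ref{lem:size} below. Since $\log D=o(K)$, Markov's inequality shows that outside a set $\mathcal B$ of measure $o(1)$ we have
\[
\Big|Y(\psi)-\sum_{g\in\G}a_gY(g)\Big|\le(\log T)^{-2}\le Be^{-\tau},
\]
and, for every $g\in\G$,
\[
|Z_g|\le e^{K/10},\qquad a_gY(g)=\operatorname{sgn}(a_g)\,Z_g\exp(l_g+S_g+\epsilon_g)\quad\text{with }|\epsilon_g|\le K/10 .
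\]

Consider a form outside $\mathcal B$ at which $q_g\ge\frac34$ for some $g\in\G_0$, and write $x=l_g+S_g$. Every other index $g'$ has $q_{g'}\le q_g/3$, so $l_{g'}+S_{g'}\le x-K$. The terms $a_{g'}Y(g')$ with $g'\in\G\setminus\{g\}$ therefore contribute at most $De^{x-4K/5}$ in total.

If $g=0$, it follows that $|Y(\psi)|\le Be^{-K/2}$. Moreover $1_{q_0<3/4}\le1-q_0+q_01_{q_0<3/4}$. So Lemmas \ref{lem:condition} and \ref{lem:freeze} give \eqref{eq:small}.

If $g\in\G$ then $B\le e^{x-K}$. If also $\pm\operatorname{sgn}(a_g)Z_g\ge c_0$, then
\[
\pm Y(\psi)\ge c_0e^{x-K/10}-De^{x-4K/5}-e^{x-K}\ge e^{x-K/2}\ge Be^{K/2}.
\]
Hence
\[
1_{\pm Y(\psi)\ge Be^{K/2}}\ge\sum_{g\in\G}q_g\,1_{\pm\operatorname{sgn}(a_g)Z_g\ge c_0}-\sum_{g\in\G}q_g\,1_{q_g<3/4}-1_{\mathcal B}.
\]
We have $\sum_{g\in\G}\E q_g=\rho(B)$ and $|\G|\le D$. So Lemmas \ref{lem:condition} and \ref{lem:freeze} give \eqref{eq:large}.

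Finally, $l_g\le-\tau/4+O(1)$ for all $g\in\G$, and $l_{g_1}=-\tau/4+O(1)$. By \eqref{eq:max},
\[
\max_{g\in\G}(l_g+S_g)=-\tau/4+O(\tau^{2/3})
\]
with probability $1-o(1)$. Since $\varepsilon\tau/K$ grows faster than $\log D$, the statements about $\rho(B)$ follow from the definition of $q_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sign}]
We may suppose that $\varepsilon<\frac12$. Recall that $t_j^{1/2}\mu_j(\psi)=\omega_jY_j(\psi)$. By Lemma \ref{lem:weights},
\begin{equation}\label{eq:omega}
e^{-K/4}\le\omega_j\le e^{K/4}
\end{equation}
outside a set of measure $o(1)$. Apply \eqref{eq:large} with $B=(\log T)^{-1/4-\varepsilon}$. For each sign, the forms with $\pm t_j^{1/2}\mu_j(\psi)\ge B$ have measure at least $c_0-o(1)$. By Lemma \ref{lem:weights} there are at least $cT^2$ of them, with $c>0$ absolute. The last assertion follows in the same way from \eqref{eq:small} with $B=(\log T)^{-1/4+\varepsilon}$.
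\end{proof}

\section{The Proof of Theorem \ref{thm:law}}

There is nothing to prove if $\psi$ is degenerate, so suppose that it is not. Let $T$ run through the given sequence, and take $B=\max(\sigma(T),1/\log T)$.

A form which satisfies \eqref{eq:omega} and $Y_j(\psi)\ge Be^{K/2}$ has $t_j^{1/2}\mu_j(\psi)/\sigma(T)\ge e^{K/4}$. A weakly convergent sequence of probability measures is tight, so there are $o(T^2)$ such forms. By Lemma \ref{lem:weights} and \eqref{eq:large}, it follows that $\rho(B)\to0$. Since $\rho(1/\log T)\to1$, we must have $B=\sigma(T)$ for all large $T$ in the sequence.

Now \eqref{eq:small}, \eqref{eq:omega} and Lemma \ref{lem:weights} show that $t_j^{1/2}|\mu_j(\psi)|/\sigma(T)\le e^{-K/4}$ for all but $o(T^2)$ forms with $T\le t_j\le2T$. The limit is therefore the point mass at $0$. \qed

\section{Upper bounds for mollified moments}\label{sec:fourth}

In this section we assume GRH and fix an admissible form $g$. All implied constants are independent of $g$.

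\subsection{The definition of the mollifier}

Write $u_p=\alpha_p^2+1+\alpha_p^{-2}$ and $\lambda_g(p)=\beta_p+\beta_p^{-1}$. Put
\[
A_\nu(p)=(\alpha_p^{2\nu}+1+\alpha_p^{-2\nu})(\beta_p^\nu+\beta_p^{-\nu}).
\]
This is a real polynomial of degree at most $\nu$ in $u_p$. It is bounded by $6p^{21\nu/64}$ at a cusp form, and by $6p^{7\nu/64}$ in the model. We have $A_1(p)=\lambda_g(p)u_p$ and $\E A_2(p)=\lambda_g(p)^2-2$.

Let $x_i=T^{\theta e^{-i}}$, so that $x_*=x_{2J}$. We divide the primes up to $x_0$ into blocks $I_i=(x_{i+1},x_i]$ for $0\le i\le I$, where $I\ll\tau$ is the largest index with $x_I\ge2$. Put $v_i=1+\sum_{p\in I_i}\lambda_g(p)^2/p$. Lemma \ref{lem:primes} shows that
\begin{equation}\label{eq:vi}
v_i\ll1\quad(i\le\tau/2),\qquad v_i\ll i+1\quad(\text{all } i),\qquad\sum_iv_i\ll\tau .
\end{equation}

For $k\ge0$ let $w_k(m)=m^{-1/\log x_k}\max(0,1-\log m/\log x_k)$, and define
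\[
\xi_p=\sum_{\nu\le5}\frac{A_\nu(p)}{\nu p^{\nu/2}},\qquad
\xi_{p,k}=\sum_{\nu\le5}\frac{A_\nu(p)}{\nu p^{\nu/2}}\,w_k(p^\nu).
\]
For $0\le k\le i$ put
\[
P_i=\sum_{p\in I_i}(\xi_p-\E\xi_p),\qquad P_{i,k}=\sum_{p\in I_i}(\xi_{p,k}-\E\xi_{p,k}).
\]
These polynomials have length at most $x_i^5$. In the model, $\xi_p$ and $\xi_{p,k}$ are $\ll|\lambda_g(p)|p^{-1/2}+p^{-25/32}$. For $p\in I_i$ we also have $1-w_k(p^\nu)\ll e^{k-i}$. Hence \eqref{eq:hoeff} holds with $v\ll v_i$ for each of
\begin{equation}\label{eq:three}
P_i,\qquad P_{i,k},\qquad e^{i-k}(P_{i,k}-P_i).
\end{equation}

The terms with $\nu\ge3$ contribute $O(1)$ to the sum of the means. So \eqref{eq:cov} gives
\begin{equation}\label{eq:mean}
m_g:=\sum_{p\le x_0}\E\xi_p=\sum_{p\le x_0}\frac{\lambda_g(p)^2-2}{2p}+O(1)=-\frac\tau2+O(\tau^{1/4}),
\end{equation}
and \eqref{eq:vi} gives
\begin{equation}\label{eq:meank}
\sum_{p\le x_k}\E\xi_{p,k}-m_g\ll\sum_iv_i\min(1,e^{k-i})\ll(k+1)^2 .
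\end{equation}

Let $\ell_i=2\lceil\ell e^{3i/4}\rceil$, where $\ell$ is a sufficiently large absolute constant. The mollifier is
\begin{equation}\label{eq:mollifier}
M_g=(c_ge^{m_g})^{-1/2}N_g,\qquad N_g=\prod_{0\le i\le I}E_{\ell_i}(-\tfrac12P_i).
\end{equation}
It is positive by \eqref{eq:trunc}. We choose $\theta$ so that $5\theta\sum_{i\ge0}\ell_ie^{-i}$ and $50\theta$ are both at most $\delta/20$. Then $M_g$ has length at most $T^{\delta/20}$. The blocks are independent in the model, so \eqref{eq:trunc}, \eqref{eq:hoeff} and \eqref{eq:vi} give $\|N_g\|_8\ll(\log T)^C$. Since $c_g\ge(\log T)^{-10}$, it follows that
\begin{equation}\label{eq:Mnorm}
\|M_g\|_8\ll(\log T)^C .
\end{equation}

\begin{lemma}\label{lem:size}
Outside a set of measure $O(D^{-10})$ we have
\[
\big|\log M_g+\tfrac12\log c_g-\tfrac14\tau+S_g\big|\le K/10 .
\]
\end{lemma}

\begin{proof}
Let $N^\pm=\prod_{i<2J}E_{\ell_i}(\pm\frac12P_i)$. Then $\A(N^\pm)\ll e^{CJ}$ by \eqref{eq:orth}, and $1/N^-\le N^+$ by \eqref{eq:trunc}. So $|\log N^-|\le K/40$ outside a set of measure $\ll e^{CJ-K/40}$.

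The set on which $|P_i|>\ell_i/5$ for some $i\ge2J$ has measure $\ll\sum_{i\ge2J}v_i/\ell_i^2\ll e^{-2J}$. Outside it, \eqref{eq:trunc} gives
\[
\log(N_g/N^-)=-\frac12\sum_{i\ge2J}P_i+O(1).
\]

In the model, $R=\frac12\sum_{i\ge2J}P_i-S_g$ is a sum of independent centered terms of size $O(p^{-25/32})$. Taking $m=\lceil K\rceil$, we get $\A(R^{2m})\le(Cm)^m$ from \eqref{eq:orth} and \eqref{eq:hoeff}. So $|R|\le K/40$ outside a set of measure at most $(C/K)^K$. The lemma follows from these three estimates and \eqref{eq:mean}.
\end{proof}

\subsection{The Proof of Proposition \ref{prop:fourth}}

Write $\mathcal L=L(\frac12,\sym^2\phi_j\times g)$. Under GRH, Chandee's inequality \cite[Theorem 2.1]{Cha} gives
\begin{equation}\label{eq:chandee}
\log\mathcal L\le\sum_{p^\nu\le x_k}\frac{A_\nu(p)w_k(p^\nu)}{\nu p^{\nu/2}}+O\Big(\frac{\log T}{\log x_k}\Big)=\sum_{p\le x_k}\xi_{p,k}+O(e^k)
\end{equation}
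when $x_k\ge10$. Here the terms with $\nu\ge6$ are $O(1)$ in total, since $6(\frac12-\frac{21}{64})>1$. When $x_k<10$ the inequality follows from the convexity bound.

Call the block $i$ \emph{good} for $\phi_j$ if $|P_{i,k}|\le\ell_i/20$ for all $k\le i$. Given $\phi_j$, let $k\in[0,I+1]$ be the least index such that all blocks $i\ge k$ are good. Put $R_0=1$, and for $k\ge1$ put
\[
R_k=\sum_{k'<k}\Big(\frac{20P_{k-1,k'}}{\ell_{k-1}}\Big)^{2\lceil e^k\rceil}.
\]
If $k\ge1$ then the block $k-1$ is not good, so $R_k\ge1$ at $\phi_j$. By \eqref{eq:trunc} we also have $\prod_{i\ge k}e^{2P_{i,k}}\ll\prod_{i\ge k}E_{\ell_i}(2P_{i,k})$. We combine these facts with \eqref{eq:watson}, \eqref{eq:meank} and \eqref{eq:chandee}, and then sum over the possible values of $k$. This gives, at every $\phi_j$ with $T\le t_j\le 2T$,
\begin{equation}\label{eq:majorant}
Z_g^4\ll\sum_{0\le k\le I+1}\exp(Ce^k)\,H_k,\qquad H_k=R_k\,N_g^4\prod_{i\ge k}E_{\ell_i}(2P_{i,k}).
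\end{equation}

Each $H_k$ is a non-negative polynomial. Since $R_k$ has length at most $T^{50\theta}$, the product $WH_k$ has length at most $T^\delta$. By \eqref{eq:hoeff} and \eqref{eq:vi}, for $k\ge1$,
\[
\|R_k\|_8\le k\big(C\sqrt k\,e^{-k/4}\big)^{2\lceil e^k\rceil}\ll\exp(-ke^k/4).
\]
Hence $\|H_k\|_4\ll(\log T)^C\exp(-ke^k/4)$ for all $k$. Multiply \eqref{eq:majorant} by $W$ and apply \eqref{eq:orth}. The error terms contribute $O(T^{-1/5})$. The terms with $k>J$ contribute $\ll(\log T)^C\exp(-e^J)\ll D^{-10}$. Thus
\begin{equation}\label{eq:reduced}
\A(WZ_g^4)\ll\sum_{k\le J}\exp(Ce^k)\,\E(WH_k)+D^{-10}.
\end{equation}

Fix $k\le J$. We evaluate $\E(WH_k)$ using the independence of the blocks. The weight $W$ depends only on the blocks $i\ge2J$. The blocks $i<k$ contribute the factor
\[
\E\Big(R_k\prod_{i<k}E_{\ell_i}(-\tfrac12P_i)^4\Big)\ll e^{Ck}\exp(-ke^k/4).
\]
For $i\ge k$ let $\Delta_i=E_{\ell_i}(-\frac12P_i)^4E_{\ell_i}(2P_{i,k})$. By \eqref{eq:trunc},
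\[
\Delta_i=e^{2(P_{i,k}-P_i)}+O\big(2^{-\ell_i}e^{C(|P_i|+|P_{i,k}|)}\big).
\]
Since $k\le J$, we have $e^{2(k-i)}v_i\ll1$ by \eqref{eq:vi}. The bounds for \eqref{eq:three} then give $\|\Delta_i-1\|_2\ll e^{k-i}v_i^{1/2}$. It follows that $\prod_{k\le i<2J}\E\Delta_i\ll1$, and that
\[
\Big\|\prod_{i\ge2J}\Delta_i-1\Big\|_2\le\prod_{i\ge2J}\big(1+\|\Delta_i-1\|_2\big)-1\ll e^{-J/2}\le D^{-10}.
\]
So the blocks $i\ge2J$ contribute $\E W+O(D^{-10})$. Altogether
\[
\E(WH_k)\ll e^{Ck}\exp(-ke^k/4)\,(\E W+D^{-10}).
\]
Inserting this in \eqref{eq:reduced} leaves a convergent sum over $k$, and the proposition follows. \qed

\section{The Proof of Proposition \ref{prop:second}}\label{sec:second}

We need a version of the quantum variance formula with a Hecke twist and a power saving. For $r=1$ and fixed $g$ the main term is the one found in \cite{Zhao,SZ}. Define the multiplicative function
\[
b(r)=\frac1{\sqrt r}\sum_{\substack{d\mid r\\ d\ \text{square-free}}}\frac{\lambda_g(r/d)}{\sqrt d}.
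\]
The following result is unconditional.

\begin{proposition}\label{prop:twisted}
Let $g$ be even, and let $r,t_g\le T^\delta$. Then
\begin{align}
\A(U(r))&=1_{r=1}+O(T^{-1/3}),\label{eq:tw0}\\
\A\big(U(r)L(\tfrac12,\sym^2\phi\times g)\big)&=2L(1,\sym^2g)\,b(r)+O(T^{-1/3}).\label{eq:tw1}
\end{align}
\end{proposition}

If $Q=\sum_{r\le T^\delta}Q_rU(r)$, then orthonormality and Cauchy--Schwarz give
\begin{equation}\label{eq:coeff}
\sum_r|Q_r|\le T^{\delta/2}\|Q\|_2 .
\end{equation}
Thus \eqref{eq:tw0} implies \eqref{eq:orth}.

We will use the local identity
\begin{equation}\label{eq:local}
L_p(s,\sym^2\phi\times g)=L_p(2s,\sym^2g)\sum_{a\ge0}U(p^a)\,\frac{\lambda_g(p^a)+p^{-s}\lambda_g(p^{a-1})}{p^{as}},
\end{equation}
where $\lambda_g(p^{-1})=0$. To verify it, put $x=\beta_pp^{-s}$, $y=\beta_p^{-1}p^{-s}$ and $F(x)=(1-\alpha_p^2x)(1-\alpha_p^{-2}x)$. Then $\sum_aU(p^a)x^a=(1+x)/F(x)$, and the sum in \eqref{eq:local} equals
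\[
\sum_{a\ge0}U(p^a)\frac{x^{a+1}(1+y)-y^{a+1}(1+x)}{x-y}=\frac{(1+x)(1+y)(1-xy)}{F(x)F(y)} .
\]
Dividing by $(1-x^2)(1-xy)(1-y^2)$ gives the left side of \eqref{eq:local}.

\subsection{The Proof of Proposition \ref{prop:second}}

Let $\mathcal L_p$ be the left side of \eqref{eq:local} at $s=\frac12$, regarded as a random variable in the model. Then $\mathcal L_p=\exp(\xi_p+O(p^{-2}))$, and
\[
\mathcal L_p/L_p(1,\sym^2g)=\sum_ab(p^a)U(p^a).
\]
If $r$ has no prime factor above $x_0$, orthonormality gives
\[
b(r)=\E\Big(U(r)\prod_{p\le x_0}\frac{\mathcal L_p}{L_p(1,\sym^2g)}\Big).
\]
Expand $WM_g^2$ in the basis $U(r)$, and use \eqref{eq:watson}, \eqref{eq:tw1}, \eqref{eq:coeff} and \eqref{eq:Mnorm}. We find that
\[
\big(1+O(T^{-1})\big)\A(WZ_g^2)=\frac{2L(1,\sym^2g)}{\prod_{p\le x_0}L_p(1,\sym^2g)}\,\E\Big(WN_g^2e^{-m_g}\prod_{p\le x_0}\mathcal L_p\Big)+O(T^{-1/5}).
\]
The fraction is $\asymp1$ by Lemma \ref{lem:primes}. Since $W\ge0$, the expectation is
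\[
\asymp\E\Big(W\prod_i\Delta_i\Big),\qquad\text{where now}\quad\Delta_i=e^{P_i}E_{\ell_i}(-\tfrac12P_i)^2 .
\]
By \eqref{eq:trunc} and \eqref{eq:hoeff}, we have $\|\Delta_i-1\|_2\ll2^{-\ell_i}e^{Cv_i}$. In view of \eqref{eq:vi}, this gives $\|\Delta_i-1\|_2\le e^{-i}/10$ once the constant $\ell$ is large enough. The blocks $i<2J$ therefore contribute a factor $\asymp1$. As in the previous section, the remaining blocks contribute $\E W+O(e^{-2J})$. \qed

\subsection{The Proof of Proposition \ref{prop:twisted}}

We use the Kuznetsov formula in the following form. Write $\eta_t(m)=\sum_{ab=m}(a/b)^{it}$.

\begin{lemma}\label{lem:kuz}
Let $H$ be smooth and supported in $[T,2T]$, with $H^{(i)}\ll_iT^{-i}$. Put $\kappa(v)=\int_0^\infty H(t)\,t\cos(2tv)\,dt$. For $m,n\le T^{10}$,
\begin{multline*}
\sum_j\omega_jH(t_j)\lambda_j(m)\lambda_j(n)+\frac2\pi\int_0^\infty H(t)\frac{\eta_t(m)\eta_t(n)}{|\zeta(1+2it)|^2}\,dt=\frac{2\kappa(0)}{\pi^2}1_{m=n}\\
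+\frac4{\pi^2}\sum_{c\le\sqrt{mn}\,T^{\delta-2}}\frac{S(m,n;c)}c\int_{|v|\le T^{\delta-1}}\cos\Big(\frac{4\pi\sqrt{mn}}c\cosh v\Big)\kappa(v)\,dv+O(T^{-100}).
\end{multline*}
\end{lemma}

\begin{proof}
Extend $H$ to an even function. Multiply its Fourier transform $\int H(t)e^{-i\xi t}dt$ by a smooth even cutoff which equals $1$ for $|\xi|\le\frac12T^{\delta-1}$ and vanishes for $|\xi|\ge T^{\delta-1}$. This defines an even entire function $\widetilde H$ which decays rapidly in horizontal strips. On the real line, $\widetilde H-H$ and its derivatives are $O_A(T^{-A}(1+|t|)^{-A})$ for every $A$.

Apply Kuznetsov's formula \cite{Kuz} to $\widetilde H$. There are no exceptional eigenvalues, so we may replace $\widetilde H$ by $H$ on the spectral side and in the diagonal term. With $x=4\pi\sqrt{mn}/c$, the coefficient of $S(m,n;c)/c$ is
\[
\frac{2i}\pi\int_{\mathbb R}J_{2it}(x)\frac{t\widetilde H(t)}{\cosh\pi t}\,dt=\frac4{\pi^2}\int_{\mathbb R}\cos(x\cosh v)\kappa(v)\,dv+O_A(T^{-A}).
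\]
Here we used the identity
\[
J_{2it}(x)-J_{-2it}(x)=\frac{2\sinh\pi t}{\pi i}\int_{\mathbb R}\cos(x\cosh v)\cos(2tv)\,dv .
\]
For $x\le1$, moving the contour to $\operatorname{Im}t=-\frac38$ bounds the coefficient by $O(T^2x^{3/4})$. With Weil's bound, this disposes of all $c$ beyond a large fixed power of $T$.

We have $\kappa(v)\ll_AT^2(1+T|v|)^{-A}$, which allows us to truncate the integral over $v$. All moments of $\kappa$ vanish, because $H$ vanishes near $0$. If $x\le4\pi T^{2-\delta}$ and $|v|\le T^{\delta/4-1}$, then $x(\cosh v-1)\ll T^{-\delta/2}$. In this range $\cos(x\cosh v)$ agrees with a Taylor polynomial in $v$ of bounded degree, up to $O(T^{-A})$. So the terms with $x\le4\pi T^{2-\delta}$ are negligible.
\end{proof}

Take $m=r^2$, $n=1$ and $H(t)=h(t/T)$. The sum over $c$ is empty, and the continuous spectrum contributes $O(T^{1+O(\delta)})$. This proves \eqref{eq:tw0}.

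\medskip
\noindent\textbf{The approximate functional equation.}
For $t\asymp T$, bounded $\operatorname{Re}s$ and $|s|\le T^{1/2}$, Stirling's formula gives
\begin{equation}\label{eq:stirling}
\frac{\cosh\pi t}{\pi}\,\Gamma\Big(\frac s2+it\Big)\Gamma\Big(\frac s2-it\Big)=t^{s-1}\Big(1+O\Big(\frac{1+|s|^3}{T^2}\Big)\Big).
\end{equation}
The terms of order $1/t$ cancel between the two factors.

Let $\phi$ be a cusp form or an Eisenstein series with spectral parameter $t\in[T,2T]$. In the second case its Hecke eigenvalues are $\eta_t(m)$, and $L(s,\sym^2\phi\times g)$ means $L(s,g)L(s+2it,g)L(s-2it,g)$. In both cases the completed $L$-function is entire, with gamma factor
\[
\pi^{-3s}\prod_{\pm}\prod_{a\in\{-1,0,1\}}\Gamma\Big(\frac{s\pm it_g}2+iat\Big),
\]
and the root number is $1$ because $g$ is even.

We write the central value in the usual way as twice a contour integral against $e^{s^2}ds/s$. On the line $\operatorname{Re}s=\delta$ we insert \eqref{eq:stirling} for $|s|\le T^\delta$, the rest of the integral being negligible. The convexity bound for the $L$-function there is $T^{1+O(\delta)}$, and by \cite{Li} it does not require the Ramanujan conjecture. Moving the contour to the right and using \eqref{eq:local}, we obtain
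\begin{equation}\label{eq:afe}
L(\tfrac12,\sym^2\phi\times g)=2\sum_{d\ \text{square-free}}\ \sum_{m\ge1}\frac{\lambda_\phi(d^2m^2)\lambda_g(m)}{d\sqrt m}\,V\Big(\frac{d^2m}{t^2}\Big)+O(T^{-1+O(\delta)}),
\end{equation}
where
\[
V(x)=\frac1{2\pi i}\int_{(2)}L(1+2s,\sym^2g)\prod_\pm\frac{\Gamma(\frac14+\frac{s\pm it_g}2)}{\Gamma(\frac14\pm\frac{it_g}2)}\,(\pi^3x)^{-s}e^{s^2}\,\frac{ds}s .
\]
Shifting the contour to the right, or to $\operatorname{Re}s=-\frac14$, gives
\[
x^iV^{(i)}(x)\ll_{i,A}T^{O(\delta)}(1+x/t_g)^{-A},\qquad V(x)=L(1,\sym^2g)+O(T^{O(\delta)}x^{1/4}).
\]
We may thus restrict to $d^2m\le T^{2+2\delta}$. Now apply Lemma \ref{lem:kuz} to the pair $(d^2m^2,r^2)$, with $H(t)=h(t/T)V(d^2m/t^2)$ rescaled by a factor $T^{O(\delta)}$.

\medskip
\noindent\textbf{The diagonal and the continuous spectrum.}
The diagonal terms have $dm=r$. By the normalization of $h$ they contribute
\[
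2L(1,\sym^2g)\,b(r)+O(T^{-1/2+O(\delta)}).
\]
By \eqref{eq:afe} for Eisenstein series, the continuous spectrum contributes
\[
\ll T^{-2+O(\delta)}\int_T^{2T}\big(1+|L(\tfrac12+2it,g)|^2\big)\,dt\ll T^{-1+O(\delta)}.
\]
The last step uses the approximate functional equation for $L(s,g)$, the mean value theorem for Dirichlet polynomials, and the Rankin--Selberg bound.

\medskip
\noindent\textbf{The off-diagonal terms.}
Here $c\le dmrT^{\delta-2}$. This forces $cd\le T^{4\delta}$, and it restricts $m$ to an interval contained in $[T^{2-O(\delta)},T^{2+2\delta}]$. Fix $c,d,v$, and the variable $t$ in the integral defining $\kappa$. The sum over $m$ is
\[
\sum_m\frac{\lambda_g(m)}{\sqrt m}\,S(d^2m^2,r^2;c)\cos\Big(\frac{4\pi dr\cosh v}c\,m\Big)V\Big(\frac{d^2m}{t^2}\Big).
\]
The phase of the cosine is linear in $m$. The Kloosterman sum is a combination of the $c$ additive characters of $m$ modulo $c$, with coefficients at most $c$. Wilton's bound, with polynomial dependence on the form \cite{God}, states that
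\[
\sum_{m\le x}\lambda_g(m)e^{2\pi i\alpha m}\ll_\varepsilon t_g^C\,x^{1/2+\varepsilon}
\]
uniformly for $\alpha\in\mathbb R$. By partial summation, our sum over $m$ is $O(T^{O(\delta)})$. The integrations over $v$ and $t$ cost $O(T^{1+\delta})$. After division by $T^2$, the off-diagonal terms contribute $O(T^{-1+O(\delta)})$. This proves \eqref{eq:tw1} when $\delta$ is small. \qed

\section{The Proof of Proposition \ref{prop:first}}

By \eqref{eq:coeff} and \eqref{eq:Mnorm}, applied to the polynomial $WM_g$, it is enough to prove the following unconditional estimate. We obtain it by integrating the pre-trace formula against $g$, in the manner of Zelditch \cite{Zel}.

\begin{proposition}
For $r,t_g\le T^\delta$ we have $\A(U(r)Y(g))\ll T^{-1/3}$.
\end{proposition}

\begin{proof}
Let $H(t)=|t|^{1/2}h(|t|/T)$. The weights $\omega_j$ cancel, so
\[
T^2\A(U(r)Y(g))=\sum_jH(t_j)\lambda_j(r^2)\mu_j(g).
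\]
We will show that this sum is $O(T^{3/2+O(\delta)})$.

With a negligible error, replace $H$ by the function $\widetilde H$ constructed in the proof of Lemma \ref{lem:kuz}. Let $k(z,w)$ be the point-pair invariant with Selberg transform $\widetilde H$. The inversion formulas \cite[Chapter 1]{Iw} show that $k\ll T^{5/2}$, and that $k(z,w)=0$ unless the hyperbolic distance $\varrho(z,w)$ is at most $T^{\delta-1}$. Apply the Hecke operator of index $r^2$ to the pre-trace formula \cite[Chapter 7]{Iw}. Up to a term which is constant in $z$, we get
\[
\sum_j\widetilde H(t_j)\lambda_j(r^2)\phi_j(z)^2+\frac1{4\pi}\int_{\mathbb R}\widetilde H(t)\eta_t(r^2)|E(z,\tfrac12+it)|^2\,dt=\frac1r\sum_\gamma k(z,\gamma z).
\]
Here $\gamma$ runs over the integer matrices of determinant $r^2$, up to sign.

Multiply by $g$ and integrate over the standard fundamental domain $\mathcal F$. The constant term and the scalar matrix contribute nothing, since $g$ has mean zero. On $\mathcal F$ we have $g\ll T^{O(\delta)}$, and the Fourier expansion gives $g(z)\ll e^{-y}$ for $y\ge T^{2\delta}$.

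For $t\asymp T$ and $y_0\ge2$, the Maass--Selberg relation bounds the integral of $|E(z,\frac12+it)|^2$ over $\mathcal F\cap\{y\le y_0\}$ by $O(\log(y_0T))$. So the continuous spectrum contributes $O(T^{3/2+O(\delta)})$.

It remains to treat the non-scalar matrices $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. If $z\in\mathcal F$ and $\varrho(z,\gamma z)\le1$, then the entries of $\gamma$ are $O(ry)$. Hence the region $y\ge T^{2\delta}$ is negligible, and only $T^{O(\delta)}$ matrices occur in the rest of $\mathcal F$. We have
\[
\sinh\frac{\varrho(z,\gamma z)}2=\frac{|cz^2+(d-a)z-b|}{2ry}.
\]
So $k(z,\gamma z)\ne0$ requires $|cz^2+(d-a)z-b|\ll T^{-1+4\delta}$. This polynomial has integer coefficients and is not zero. If it is constant, the inequality is impossible. Otherwise $z$ lies within $O(T^{-1/2+2\delta})$ of one of its roots, and so in a subset of $\mathcal F$ of area $O(T^{-1+4\delta})$. The non-scalar matrices therefore contribute $O(T^{5/2-1+O(\delta)})$, as required.
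\end{proof}

\end{document}
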